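# Sublinear blow-ups attain the noncommutative rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A=A_0x_0+\dots+A_mx_m$ be a linear symbolic matrix in which $A_1,\dots,A_m$ have rank at most $r$. Iwamasa proved that the $k$-th blow-up of $A$ attains the noncommutative rank whenever $k\ge r$. We show that $k\ge 6r^{4/5}(\log_2 r)^{2/5}$ suffices in characteristic zero, for $r\ge2$. This also makes the Derksen–Makam bound $k\ge n-1$ for arbitrary $n\times n$ matrices sublinear. Over every field we show that $k>r/2$ suffices, and that no $k<\sqrt r$ does.

## 1. Introduction

Let $F$ be a field and $A=\sum_{i=0}^m A_ix_i$ with $A_i\in F^{p\times q}$. The $k$-th blow-up is $A^{(k)}=\sum_i A_i\otimes X_i$, where the $X_i$ are generic $k\times k$ matrices. We use two standard descriptions of the noncommutative rank, from [IQS] and [FR] respectively:

$$\operatorname{ncrk}A=\max_{k\ge1}\tfrac1k\operatorname{rk}A^{(k)}=q-\max_{U\le F^q}\Big(\dim U-\dim\sum_iA_iU\Big).\tag{1}$$

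We say that $k$ *attains the nc-rank* if $\operatorname{rk}A^{(k)}=k\operatorname{ncrk}A$.

### Previous results

Hrubeš and Wigderson [HW] asked how large $k$ must be. For $n\times n$ matrices, Derksen and Makam [DM] proved that every $k\ge n-1$ suffices and that $k\ge\lfloor\sqrt{n+1}\rfloor$ can be necessary.

For rank-one coefficients $k=1$ suffices [Lo, IKS]. For skew-symmetric coefficients of rank two, $k=2$ suffices [OS]. Iwamasa [Iw, Theorem 1.1] unified these results: if $\operatorname{rk}A_i\le r$ for $i\ge1$, then every $k\ge r$ suffices. To my knowledge, these linear bounds are the best general ones known.

### New results

In Theorems 1 and 3, the matrix $A_0$, the size of $A$ and the number of variables are arbitrary.

**Theorem 1.** *Let $\operatorname{char}F=0$, $r\ge2$, and $\operatorname{rk}A_i\le r$ for $1\le i\le m$. Then every integer*
$$k\ \ge\ 6\,r^{4/5}(\log_2 r)^{2/5}$$
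*attains the nc-rank of $A$.*

The null cone of the left-right action of $\mathrm{SL}_n\times \mathrm{SL}_n$ on matrix tuples consists of the tuples of nc-rank less than $n$. The invariants $\det\sum A_i\otimes T_i$, with $T_i\in F^{k\times k}$, have degree $nk$; see [DM]. Taking $r=n$ therefore gives the following. The previous degree bound was $n(n-1)$.

**Corollary 2.** *In characteristic zero and for $n\ge2$, every $k\ge 6n^{4/5}(\log_2n)^{2/5}$ attains the nc-rank of every $n\times n$ linear symbolic matrix. The null cone is cut out by invariants of degree $O(n^{9/5}\log^{2/5}n)$.*

**Theorem 3.** *Over any field, if $\operatorname{rk}A_i\le r$ for $1\le i\le m$, then every integer $k>r/2$ attains the nc-rank of $A$.*

**Proposition 4.** *Over any field, if $k^2<r$, there is an $A$ with $\operatorname{rk}A_i\le r$ for $i\ge1$ whose nc-rank is not attained by $k$.*

Thus Theorem 3 is optimal for $r=1,2,3,5$. In characteristic zero the optimal exponent of $r$ lies between $1/2$ and $4/5$. I do not determine it, and I do not prove a sublinear bound in positive characteristic.

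### Method and credits

To prove Theorem 1, we perturb a direct sum of two or three independent generic $a\times a$ tuples, while degenerating $A$ in an optimal way. If the first-order term of the perturbation is singular, we construct a better degeneration. The gain comes from a divisibility: a vector space naturally attached to two independent blocks has dimension divisible by $a^2$, and not merely by $a$.

Several ingredients adapt known ideas.

- Lemma 8, and the use of many copies to encode a lexicographic objective in Section 5, are adapted from [Iw].
- The lattice modifications follow Langton [La]; see [Hi] for their use with the nc-rank.
- The specialization in Section 5 is modelled on the "going down" of fixed points in [RY].
- Lemma 9 is in the spirit of the Grauert–Mülich theorem [GM].
- The logarithm comes from the rank concentration argument of identity testing [ASS, AFGS].
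- Section 7 uses the Wong sequences of [IKQS] and a lemma of [Iw].

## 2. Reductions and the lower bound

By (1), all ranks in question are unchanged by field extension. Passing to a maximal submatrix that is invertible over the free skew field does not increase the ranks of the coefficients. So in proving Theorems 1 and 3 we assume that **$F$ is algebraically closed, $A$ is $n\times n$, and $\operatorname{ncrk}A=n$.**

Multiplying $A^{(k)}$ by $I\otimes X_0^{-1}$ lets us take $X_0=I$. For a linear symbolic matrix $B$ and a tuple $X=(X_1,\dots,X_m)$, write
$$B(X)=B_0\otimes I+\sum_{i\ge1}B_i\otimes X_i.$$
Call $k$ *good* if $A(X)$ is invertible for some $k\times k$ tuple over an extension of $F$. This is equivalent to $k$ attaining the nc-rank. Some $k$ is good by (1). Block diagonal tuples show that sums of good sizes are good.

Sections 3–6 prove the following statement.

**Proposition 5.** *Let $\operatorname{char}F=0$, let $a,r\ge2$, and suppose $\operatorname{rk}A_i\le r$ for $i\ge1$. Put $c=r^2(\log_2r)/a^2$. If*
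$$c^2<a\qquad\text{and}\qquad 4cr<a^2,\tag{2}$$
*then $Ta$ is good for every $T\ge2$.*

*Proof of Theorem 1.* Put $\theta=r^{4/5}(\log_2r)^{2/5}$. If $r<16$, then $6\theta\ge r$, and we apply Theorem 3, which is proved independently in Section 7.

Let $r\ge16$, so that $\theta\ge16$. For an integer $a>\theta$ we have $c^2=\theta^5/a^4<a$. Also $a^6>16\theta^5\ge256r^4$, so $4cr<4r\sqrt a<a^2$. Hence $2a$ and $3a$ are good.

This covers every even $k\ge6\theta$. If $k\ge6\theta$ is odd, let $a$ be the odd integer in $(\theta,\theta+2]$. Then $k=3a+2a'$ with $2a'\ge3\theta-6>2\theta$, so $k$ is good. ∎

*Proof of Proposition 4.* This is a variant of the construction in [DM]. Put $s=k^2+1\le r$. Let $A$ be the coefficient matrix of the square linear system
$$z_{ij}-x_iw_j=0\quad(1\le i,j\le s),\qquad \sum_j y_jz_{ij}=0\quad(1\le i\le s)$$
in the unknowns $w_j,z_{ij}$, with constant part $A_0$. The coefficient of each variable $x_i$ or $y_j$ has rank $s$.

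Eliminating the $z_{ij}$ leaves the block matrix $(y_jx_i)_{i,j}$. It is singular on $k\times k$ matrices, because the $x_i$ are then linearly dependent. For the $s\times s$ matrix units $x_i=E_{1i}$ and $y_j=E_{j1}$, it is the permutation matrix $\sum E_{ij}\otimes E_{ji}$. So $A$ has full nc-rank. ∎

## 3. Symmetry and derivative rank

In Sections 3–6, $F$ has characteristic zero and $V=F^a$. A field written as a subscript denotes extension of scalars.

### Divisibility

Let $\zeta$ be a primitive $a$-th root of unity. Let $H\le \mathrm{GL}(V)$ be the finite Heisenberg group generated by the cyclic shift and $\operatorname{diag}(1,\zeta,\dots,\zeta^{a-1})$. We use these standard facts.

- The centre of $H$ is generated by $\zeta I$, and elements of $H$ commute up to scalars.
- $H$ spans $\operatorname{End}V$.
- Every linear character of $H$ has the form $g\mapsto ghg^{-1}h^{-1}$ for some $h\in H$.
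- $V$ is the only irreducible representation on which $\zeta I$ acts as $\zeta$. The same holds for $V^*$ and $\zeta^{-1}$.

Let $G=H^T$, and let $V_t$ denote $V$ with $G$ acting through its $t$-th factor. A rational function field $K=F(z_1,\dots,z_N)$ is *admissible* if $G$ acts on it over $F$, multiplying each $z_i$ by a linear character.

A *$G$-space* is a finite-dimensional $K$-space with a semilinear $G$-action. It has *weight* $w\in\mathbb Z^T$ if, for each $t$, the element $\zeta I$ of the $t$-th factor acts as $\zeta^{w_t}$. Write $\mathbf 1_t$ for the $t$-th unit vector.

Suppose $N\ge1$. Write $K=\bar K(z)$ with $z=z_N$, and put $O=\bar K[z]_{(z)}$. Every $G$-space has a $G$-stable $O$-lattice $\Lambda$, namely the sum of the translates of any lattice. Its *reduction* $\Lambda/z\Lambda$ is a $G$-space over $\bar K$ of the same dimension and weight.

**Lemma 6.** *A $G$-space of weight $\pm\mathbf 1_t$ has dimension divisible by $a$. A $G$-space of weight $\mathbf 1_t-\mathbf 1_s$, with $s\ne t$, has dimension divisible by $a^2$.*

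*Proof.* By repeated reduction we may assume $K=F$. On restriction to the relevant factors of $G$, the space is a sum of copies of $V_t$, of $V_t^*$, or of $V_t\otimes V_s^*$. ∎

In the *standard setting*, $K$ is generated by the entries of independent generic $a\times a$ matrices. Each such matrix $X$ is attached to an index $s$, and $G$ acts on its entries by $g(X)=g_s^{-1}Xg_s$. The action on the span of the variables factors through an abelian group. It is therefore diagonalizable, so $K$ is admissible. Multiplication by $X$ on $(V_s)_K$ commutes with $G$.

### Derivative rank

Let $K$ be a rational function field whose variables include the entries of an $a\times a$ matrix $X$. Let $\partial_{\alpha\beta}$ be the derivative with respect to the $(\alpha,\beta)$ entry of $X$.

Let $E$ be a finite-dimensional $F$-space and $Z\le E_K$. Each $\partial_{\alpha\beta}$ induces a $K$-linear map $Z\to E_K/Z$. Define
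$$\nabla_XZ:Z^a\to(E_K/Z)^a,\qquad (v_\beta)_\beta\mapsto\Big(\sum_\beta\partial_{\alpha\beta}v_\beta\Big)_\alpha,$$
and put $\rho_X(Z)=\operatorname{rk}\nabla_XZ$. For a matrix $L$ over $K$, let $\rho_X(L)$ be the rank of the block matrix $(\partial_{\alpha\beta}L)_{\alpha,\beta}$. Adjoining further variables to $K$ changes neither quantity.

We say that $Z$ is *free of $X$* if its reduced echelon basis does not involve $X$.

**Lemma 7.**

1. *$\rho_X(Z)=0$ if and only if $Z$ is free of $X$.*
2. *Both $\rho_X(Z+Z')$ and $\rho_X(Z\cap Z')$ are at most $\rho_X(Z)+\rho_X(Z')$.*
3. *For images and preimages, both $\rho_X(LZ)$ and $\rho_X(L^{-1}Z)$ are at most $\rho_X(Z)+\rho_X(L)$.*
4. *If $L=L_0+C\otimes X$ with $L_0,C$ not involving $X$, then $\rho_X(L)=\operatorname{rk}C$.*
5. *In the standard setting, let $X$ be attached to $s$. If $E$ is a representation of $G$ of weight $w$ and $Z$ is $G$-stable, then $\nabla_XZ$ is a $G$-map $V_s^*\otimes Z\to V_s^*\otimes(E_K/Z)$. Its image has weight $w-\mathbf 1_s$.*

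*Proof.* (1) A derivative of an echelon basis vector vanishes in every pivot position. So it lies in $Z$ only if it is zero. In characteristic zero this gives the claim.

(2) On $Z^a$, the map $\nabla_X(Z+Z')$ factors through $\nabla_XZ$, and similarly on $Z'^a$. For the intersection, use the embedding of $E_K/(Z\cap Z')$ in $E_K/Z\oplus E_K/Z'$.

(3) By the Leibniz rule, $\nabla_X(LZ)\circ L$ and $L\circ\nabla_XZ$ differ by a map of rank at most $\rho_X(L)$. The same holds for $L\circ\nabla_X(L^{-1}Z)$ and $\nabla_XZ\circ L$. In the first case $L:Z\to LZ$ is surjective. In the second, $L$ is injective on the quotients.

(4) The block matrix $\sum E_{\alpha\beta}\otimes E_{\alpha\beta}$ has rank one.

(5) For $y\in\operatorname{End}V$, let $\partial_y$ be the derivative of $X$ in direction $y$. Then $g\partial_yg^{-1}=\partial_{g_syg_s^{-1}}$. So $y\otimes v\mapsto\partial_yv$ is a $G$-map $V_s\otimes V_s^*\otimes Z\to E_K/Z$. Moving the first factor to the target gives $\nabla_XZ$. ∎

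The *support* of $Z\le E_K\otimes V$ is the smallest subspace $S\le E_K$ with $Z\le S\otimes V$. We denote it by $\operatorname{supp}Z$.

For a subspace defined over a rational function field $K_0(y)$, its *$K_0$-hull* is the smallest $K_0$-subspace whose scalar extension contains it. The hull is spanned by the coefficients of those vectors of the subspace that are polynomial in $y$.

**Lemma 8.** *In the standard setting with $T=1$, let $E$ have weight $0$ and let $Z\le E_K\otimes V$ be $H$-stable. If $\dim E\cdot\rho_X(Z)<a^2$, then $\operatorname{supp}Z$ is free of $X$.*

*Proof.* Put $S=\operatorname{supp}Z$. Then $S\otimes V=\sum_{h\in H}(1\otimes h)Z$. Every partial sum is $H$-stable, so its dimension is divisible by $a$. Hence $\dim S$ summands suffice, and
$$a\rho_X(S)=\rho_X(S\otimes V)\le\dim E\cdot\rho_X(Z)<a^2.$$
By Lemmas 6 and 7(5), $a$ divides $\rho_X(S)$. So $\rho_X(S)=0$. ∎

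## 4. One variable sees little of the kernel

In this section $T=1$ and $K=F(X_1,\dots,X_m)$, in the standard setting.

For a $K$-space $P$ with a distinguished subspace $Z\le P\otimes V$, define the *density*
$$\mu(P)=\max_{0\ne R\le P}\frac{\dim(Z\cap(R\otimes V))}{\dim R},\qquad \mu(0)=0.$$
A quotient of $P$ carries the image of $Z$. We need three observations.

**(a)** $\mu(P_1\oplus P_2)=\max(\mu(P_1),\mu(P_2))$. To see this, compare $R$ with its intersection with $P_1$ and its projection to $P_2$.

**(b)** If $R$ attains $\mu(P)$ and $\phi$ is a linear map defined on $R^b$, then
$$\dim(\phi\otimes1)\big((Z\cap(R\otimes V))^b\big)\ge\mu(P)\operatorname{rk}\phi.$$
This follows by applying (a) to $\ker\phi$.

**(c)** The numerator in the definition is supermodular in $R$. So sums of maximizers are maximizers, and there is a unique largest one.

**Lemma 9.** *Let $H$ act trivially on $E$. Let $Z\le E_K\otimes V$ be $H$-stable, with $\rho_{X_i}(Z)\le r$ for all $i$. For every $I\subseteq\{1,\dots,m\}$ there is a subspace $S_I\le\operatorname{supp}Z$ that is closed under differentiation in the entries of the $X_i$, $i\in I$, and satisfies*
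$$\mu(E_K/S_I)\le|I|r/a.$$

*Proof.* Write $\nabla_I=(\nabla_{X_i})_{i\in I}$. Put $S_0=\operatorname{supp}Z$. Let $S_{\ell+1}$ consist of those $v\in S_\ell$ whose derivatives in the entries of the $X_i$, $i\in I$, all lie in $S_\ell$. These are decreasing $H$-stable subspaces. Let $S_I$ be their limit. Put $\mu_\ell=\mu(E_K/S_\ell)$, so that $\mu_0=0$.

Let $D_\ell$ be the image of $(Z\cap(S_\ell\otimes V))^a$ under $\nabla_IZ$. Let $r_\ell$ be the dimension of the image of $D_\ell$ when every component is reduced modulo $Z+S_\ell\otimes V$. This reduction kills $D_{\ell+1}\le D_\ell$. Hence $r_\ell\le\dim D_\ell-\dim D_{\ell+1}$, and
$$\sum_\ell r_\ell\le\dim D_0\le|I|r.$$
It now suffices to prove
$$\mu_{\ell+1}\le\mu_\ell+r_\ell/a.\tag{3}$$

We may assume $S_{\ell+1}\ne E_K$. Let $R/S_{\ell+1}$ be the largest maximizer in $E_K/S_{\ell+1}$. By uniqueness, $R$ is $H$-stable.

If $R\not\le S_\ell$, apply (b) to the nonzero projection $R/S_{\ell+1}\to E_K/S_\ell$. This gives $\mu_{\ell+1}\le\mu_\ell$.

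If $R\le S_\ell$, then $\nabla_IS_\ell$ induces a map
$$\phi:(R/S_{\ell+1})^a\to(E_K/S_\ell)^{a|I|}.$$
It is nonzero because $R\ne S_{\ell+1}$. By Lemmas 6 and 7(5), $\operatorname{rk}\phi\ge a$.

Let $Z'$ be the image of $(Z\cap(R\otimes V))^a$ under $\phi\otimes1$. By (b), $\dim Z'\ge\mu_{\ell+1}\operatorname{rk}\phi$. Modulo the image of $Z^{a|I|}$, the map $\phi\otimes1$ agrees with $\nabla_IZ$, so there $Z'$ has dimension at most $r_\ell$. The intersection of $Z'$ with the image of $Z^{a|I|}$ lies in $(\operatorname{im}\phi)\otimes V$. By (a), it has dimension at most $\mu_\ell\operatorname{rk}\phi$. Therefore
$$\mu_{\ell+1}\operatorname{rk}\phi\le\mu_\ell\operatorname{rk}\phi+r_\ell,$$
which gives (3). ∎

**Proposition 10.** *Let $B$ be an $n\times n$ linear symbolic matrix over $F$ with $\operatorname{rk}B_i\le r$ for $i\ge1$, where $r\geq 2$. Put $c=r^2(\log_2r)/a^2$. Let $X,X'$ be independent generic $a\times a$ tuples, and fix $j\ge1$. Consider the maps*
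$$\ker B(X)\to\operatorname{coker}B(X')$$
*induced by $B_j\otimes y$, for $y\in\operatorname{End}V$.*

*They all vanish on an $H$-stable subspace $\mathcal K^j\le\ker B(X)$ of codimension at most $ca$ that is defined over $F(X)$. Their images span a space of dimension at most $ca$.*

*Proof.* Let $\mathcal K$ and $\mathcal L$ be the right and left kernels of $B(X)$. Let $P\le F^n$ and $P'\le(F^n)^*$ be the $F$-hulls of their supports.

The matrix $B_j$ defines a bilinear form on $P'\times P$. Dividing by its two radicals gives mutually dual spaces $E^*$ and $E$ of dimension at most $r$. Let $Z\le E_K\otimes V$ and $Z'\le E_K^*\otimes V^*$ be the images of $\mathcal K$ and $\mathcal L$.

The left kernel of $B(X')$ has the same hull $P'$. So the pairing $l(B_j\otimes y)v$, for $l$ in that left kernel and $v\in\mathcal K$, depends only on the images of $l$ and $v$ modulo the radicals. We take $\mathcal K^j=\ker(\mathcal K\to Z)$. It then suffices to prove that $\dim Z$ and $\dim Z'$ are at most $ca$. Transposition exchanges these two assertions, so we prove the first.

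Put $S=\operatorname{supp}Z$ and $S'=\operatorname{supp}Z'$. Differentiating $B(X)v=0$ in the entries of $X_j$ gives $l(B_j\otimes y)v=0$ for all $l\in\mathcal L$, $v\in\mathcal K$ and $y$. Hence $S'\perp S$.

The span of all iterated derivatives of vectors of $S'$ is defined over $F$, by Lemma 7(1). The $F$-hull of $S'$ is $E^*$, so this span is $E_K^*$.

We claim that derivatives involving at most $\log_2r$ scalar variables already span $E_K^*$. Take a basis $q_1,q_2,\dots$ of $S'$. Order the pairs $(\partial^\omega,h)$ first by a degree-lexicographic order on the derivative monomial $\partial^\omega$, and then by $h$. Call a pair *essential* if $\partial^\omega q_h$ is not in the $K$-span of the vectors of earlier pairs.

The essential pairs give a basis, so there are at most $r$ of them. By the Leibniz rule, a nonessential pair stays nonessential when its monomial is multiplied by a further derivative. So if $(\partial^\omega,h)$ is essential, then so is the pair formed by $h$ and any divisor of $\partial^\omega$. A monomial in $b$ distinct variables has at least $2^b$ divisors. This proves the claim.

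By Lemma 7, $\rho_{X_i}(Z)\le r$, so Lemma 9 applies. The annihilator of $S_I$ contains $S'$ and is closed under differentiation in the $X_i$, $i\in I$. The claim therefore gives
$$\bigcap_{|I|\le\log_2r}S_I=0.$$
So $E_K$ embeds in $\bigoplus_{|I|\le\log_2r}E_K/S_I$. By (a),
$$\dim Z\le\dim E\cdot\frac{r\log_2r}{a}\le ca.\qquad∎$$

## 5. Equivariant pencils of small width

Let $K$ be admissible for $G=H^T$. An *equivariant pencil* consists of:

- $G$-spaces $\mathcal K=\bigoplus_t\mathcal K_t$ and $\mathcal C=\bigoplus_t\mathcal C_t$, where $\mathcal K_t$ and $\mathcal C_t$ have weight $\mathbf 1_t$;
- a $K$-linear $G$-map $J:\mathcal K\to\mathcal C$;
- finitely many *arrows* $e:s\to t$ with $s\ne t$, each with an $F$-linear map
$$\Gamma_e:\operatorname{Hom}_F(V_s,V_t)\to\operatorname{Hom}_K(\mathcal K_s,\mathcal C_t)$$
satisfying $g\Gamma_e(y)g^{-1}=\Gamma_e(g_tyg_s^{-1})$.

An arrow has *width at most $c$* if the common kernel of the maps $\Gamma_e(y)$ has codimension at most $ca$, and their images span a space of dimension at most $ca$. We extend $\Gamma_e(y)$ by zero to all of $\mathcal K$. For a subspace $U$, put $\Gamma_eU=\sum_y\Gamma_e(y)U$.

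Take an independent generic matrix $Y_e$ for each arrow. Over $\Omega=K(Y)$, put
$$\Gamma(Y)=J+\sum_e\Gamma_e(Y_e),\qquad\kappa=\ker\Gamma(Y).$$
Extend the action of $G$ to $\Omega$ by $g(Y_e)=g_t^{-1}Y_eg_s$. Then $\Gamma(Y)$ commutes with $G$, so $\kappa$ and its $K$-hull are $G$-stable. The field $\Omega$ need not be admissible for $G$, but it is admissible for the diagonal subgroup $H\le G$.

**Proposition 11.** *Suppose all arrows have width at most $c$, where $c^2<a$. Let $U$ be the $K$-hull of $\kappa$, and put $W=\sum_e\Gamma_eU$. Then*
$$\Gamma_e\kappa=(\Gamma_eU)_\Omega\quad\text{for every }e,\tag{4}$$
$$JU\le W\qquad\text{and}\qquad\dim U-\dim W=\dim\kappa.\tag{5}$$

*Proof.* **Step 0: (4) implies (5).** We have $J\kappa\le W_\Omega$, and hence $JU\le W$. So $\Gamma(Y)$ maps $U_\Omega$ to $W_\Omega$ with kernel $\kappa$.

For $v\in\kappa$, differentiating $\Gamma(Y)v=0$ in $Y_e$ gives $\Gamma_e(y)v=-\Gamma(Y)\partial_yv$, and $\partial_yv\in U_\Omega$. By (4), the map $U_\Omega\to W_\Omega$ is therefore surjective. This proves (5).

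**Step 1: the case $K=F$.** Fix an arrow $e:s\to t$. The quotient of $\mathcal K_s$ by the common kernel is a sum of at most $c$ irreducible representations $V_s\otimes\beta$. The span of the images is a sum of at most $c$ irreducible representations $V_t\otimes\alpha$. Here $\alpha$ and $\beta$ denote linear characters of $G$.

Since $s\ne t$, the representation $\operatorname{Hom}(V_s,V_t)$ is irreducible. The component of $\Gamma_e$ between two such summands vanishes unless $\alpha\beta^{-1}$ is trivial on the other factors of $G$. In that case, Schur's lemma and the description of the characters of $H$ show that it is a scalar multiple of $y\mapsto hyh'$ for some $h,h'\in H$.

There are at most $c^2$ components. Identify every $V_t$ with $V$. We obtain
$$\Gamma_e(y)=P_e(1_{E_e}\otimes y)Q_e,\qquad Q_e:\mathcal K\to E_e\otimes V,\qquad\dim E_e\le c^2.$$
Each component $\mathcal K\to V$ of $Q_e$ commutes with the diagonal group $H$ up to a linear character. So $Q_e$ is $H$-equivariant for a suitable weight-$0$ action on $E_e$.

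By Lemma 7, for every arrow $e'$,
$$\rho_{Y_{e'}}(Q_e\kappa)\le\rho_{Y_{e'}}(\Gamma(Y))\le c^2.$$
As $c^4<a^2$, Lemma 8 shows that $S=\operatorname{supp}(Q_e\kappa)$ is defined over $F$. So is $\Gamma_e\kappa=P_e(S\otimes V)$. This is equivalent to (4).

**Step 2: a statement that survives reduction.** Add one more arrow $\Gamma_*$ of width at most $c$. It has its own target $\mathcal C_*$ and is not included in $\Gamma(Y)$. Fix an integer $N>\dim\mathcal C_*$. For $U'\le\mathcal K$, put
$$\Gamma U'=JU'+\sum_e\Gamma_eU',\qquad \delta(U')=N(\dim U'-\dim\Gamma U')-\dim\Gamma_*U'.$$
Let $\Delta=\max_{U'}\delta(U')$. In Step 3 we prove
$$N\dim\kappa-\dim\Gamma_*\kappa\le\Delta.\tag{6}$$

To deduce (4), let $\Gamma_*$ be a copy of $\Gamma_e$. Let $U'$ maximize $\delta$, and put $\chi=\dim U'-\dim\Gamma U'$. By (6) and the choice of $N$, we have $\dim\kappa\le\chi$. On the other hand, $\dim(\kappa\cap U'_\Omega)\ge\chi$.

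Hence $\dim\kappa=\chi$ and $\kappa\le U_\Omega\le U'_\Omega$. Now (6) gives $\dim\Gamma_e\kappa\ge\dim\Gamma_eU'$, which forces (4).

**Step 3: proof of (6).** We use induction on the number of variables of $K$. For $K=F$, the argument of Step 1 applies to $\Gamma_*$ as well. Together with (5), it shows that the left side of (6) equals $\delta(U)$.

Now let $K=\bar K(z)$. Choose $G$-stable lattices in $\mathcal K$, $\mathcal C$ and $\mathcal C_*$ that are respected by $J$ and by all $\Gamma_e(y)$ and $\Gamma_*(y)$. This is possible after scaling the target lattices. Reduction gives data of the same kind over $\bar K$, which we mark with bars. Ranks do not increase under reduction, so neither do widths.

The saturated lattice in $\kappa$ reduces to a subspace of $\bar\kappa$ of dimension $\dim\kappa$. So either $\dim\bar\kappa>\dim\kappa$, or the dimensions agree and $\dim\bar\Gamma_*\bar\kappa\le\dim\Gamma_*\kappa$. In both cases, induction gives
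$$N\dim\kappa-\dim\Gamma_*\kappa\le N\dim\bar\kappa-\dim\bar\Gamma_*\bar\kappa\le\bar\Delta.$$
It remains to choose the lattices so that $\bar\Delta\le\Delta$.

Consider the space of maps $\mathcal K^N\to\mathcal C^N\oplus\mathcal C_*$ spanned by two families:

- $J$ and the $\Gamma_e(y)$, from any copy of $\mathcal K$ to any copy of $\mathcal C$;
- the $\Gamma_*(y)$, from any copy of $\mathcal K$ to $\mathcal C_*$.

Any subspace of $\mathcal K^N$ can be enlarged to one of the form $U'^N$ without changing its image under this space. By (1), the corresponding linear symbolic matrix has nc-rank $N\dim\mathcal K-\Delta$. Fix a blow-up size $b$ attaining it.

In lattice bases, consider the least $z$-adic order of a minor of size $b(N\dim\mathcal K-\Delta)$ of this blow-up. It is a nonnegative integer that depends only on the lattices. Choose the lattices to minimize it.

Suppose $\bar\Delta>\Delta$. The function $\bar\delta$ is supermodular, so it has a unique largest maximizer $\bar U$. By uniqueness, $\bar U$ is $G$-stable. Replace the three lattices by $z^{-1}$ times the preimages of $\bar U$, $\bar\Gamma\bar U$ and $\bar\Gamma_*\bar U$. The new lattices are again $G$-stable and are respected by all the maps.

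In adapted bases, this divides $bN\dim\bar U$ columns of the blow-up by $z$. It multiplies $b(N\dim\bar\Gamma\bar U+\dim\bar\Gamma_*\bar U)$ rows by $z$. Each minor under consideration omits only $b\Delta$ columns. So its order changes by at most
$$-(bN\dim\bar U-b\Delta)+b(N\dim\bar\Gamma\bar U+\dim\bar\Gamma_*\bar U)=b(\Delta-\bar\Delta)<0.$$
This contradicts the choice of lattices. ∎

## 6. Proof of Proposition 5

### Step 1: an optimal model

A *model* of $A$ is a linear symbolic matrix $\mathcal A=LAR$, with $L,R\in \mathrm{GL}_n(F((\varepsilon)))$, whose coefficients have entries in $F[[\varepsilon]]$. Write
$$\mathcal A=B+\varepsilon B'+O(\varepsilon^2).$$
Let $\nu$ be the $\varepsilon$-adic order of $\det L\det R$. Taking the determinant of a nonsingular blow-up shows that $\nu\ge0$.

The *score* of the model is
$$\dim\ker B(X)-a\nu,$$
where $X$ is a generic $a\times a$ tuple. Scores are integers at most $an$. Fix a model of maximal score.

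For $i\ge1$, the coefficient $\mathcal A_i$ factors through $F[[\varepsilon]]^r$. Hence
$$\operatorname{rk}B_i\le r,\qquad\operatorname{rk}B'_i\le2r.$$

### Step 2: the first-order pencil

Let $X^1,\dots,X^T$ be independent generic $a\times a$ tuples, with $X^t$ attached to $t$. Put $K=F(X^1,\dots,X^T)$, and
$$\mathcal K_t=\ker B(X^t)\le K^n\otimes V_t,\qquad\mathcal C_t=\operatorname{coker}B(X^t).$$
Let $J$ be induced by the maps $B'(X^t)$. For $1\le j\le m$ and $s\ne t$, take an arrow $e=(j,s,t)$ from $s$ to $t$, with $\Gamma_e(y)$ induced by $B_j\otimes y$.

This is an equivariant pencil. By Proposition 10, its arrows have width at most $c$. Write $\mathcal K_s^j\le\mathcal K_s$ for the subspace given by that proposition.

Let $\mathbf X_j=X_j^1\oplus\dots\oplus X_j^T$. Let $\mathbf Y_j$ have zero diagonal blocks and $(t,s)$ block $Y_{(j,s,t)}$. Then
$$\mathcal A(\mathbf X+\varepsilon\mathbf Y)=B(\mathbf X)+\varepsilon M+O(\varepsilon^2),\qquad M=B'(\mathbf X)+\sum_{j\ge1}B_j\otimes\mathbf Y_j,$$
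and
$$\kappa=\ker B(\mathbf X)\cap M^{-1}(\operatorname{im}B(\mathbf X)).\tag{7}$$

Suppose that $Ta$ is not good. Then $\mathcal A(\mathbf X+\varepsilon\mathbf Y)$ has a kernel vector over $\Omega[[\varepsilon]]$ with nonzero constant term. That constant term lies in $\kappa$, so $\kappa\ne0$.

Let $U=\bigoplus U_t$ and $W=\bigoplus W_t$ be the $G$-stable spaces of Proposition 11, decomposed by weight. The construction is symmetric under permutations of the blocks. So (5) gives
$$JU_1\le W_1,\qquad\dim U_1>\dim W_1.\tag{8}$$
We will use these spaces to construct a model of larger score.

### Step 3: separating the blocks

For $e=(j,s,t)$, let $\widetilde W_e\le K^n\otimes V_t$ be the preimage of $\Gamma_eU\le\mathcal C_t$.

**Claim.** *$\widetilde W_e$ is defined over $F(X^t)$, and $U_s+\mathcal K_s^j$ is defined over $F(X^s)$.*

Let $\kappa_s$ be the projection of $\kappa$ to the $s$-th block. Its $K$-hull is $U_s$. By (7) and Lemma 7, for every matrix variable $X_i^u$,
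$$\rho_{X_i^u}(\kappa_s)\le r+2r+r=4r.\tag{9}$$

By (4), we have
$$(\widetilde W_e)_\Omega=\operatorname{im}B(X^t)+\sum_{h\in H}(B_j\otimes h)\kappa_s.$$
All partial sums are stable under the diagonal group $H$, so their dimensions are divisible by $a$. The total dimension exceeds $\operatorname{rk}B(X^t)$ by at most $ca$. Hence at most $c$ of the terms indexed by $h$ are needed.

For $u\ne t$, (9) and (2) now give
$$\rho_{X_i^u}(\widetilde W_e)\le4cr<a^2.$$
But $\widetilde W_e$ is a $G$-stable subspace over $K$ of weight $\mathbf 1_t$. By Lemmas 6 and 7(5), $\rho_{X_i^u}(\widetilde W_e)$ is divisible by $a^2$. So it is zero. This proves the first assertion.

For the second, take independent copies $Y^{(1)},Y^{(2)},\dots$ of $Y$, and put
$$Z_\ell=\mathcal K_s^j+\kappa_s(Y^{(1)})+\dots+\kappa_s(Y^{(\ell)}).$$
These spaces lie in a scalar extension of $\mathcal K_s$. They are stable under the diagonal group $H$, so their dimensions are divisible by $a$. Since $\mathcal K_s^j$ has codimension at most $ca$, we have $Z_{\ell+1}=Z_\ell$ for some $\ell\le c$.

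The space $Z_\ell$ is free of $Y^{(\ell+1)}$ and contains $\kappa_s(Y^{(\ell+1)})$. So it contains the hull $U_s$, and it is the scalar extension of $U_s+\mathcal K_s^j$. For $u\ne s$ we obtain
$$\rho_{X_i^u}(U_s+\mathcal K_s^j)\le4cr<a^2.$$
Divisibility by $a^2$ again forces this number to vanish. The claim follows.

### Step 4: a better model

Let $P\le F^n$ be the $F$-hull of $\operatorname{supp}U_s$. By symmetry, $P$ does not depend on $s$. Put $Q=\sum_{j\ge1}B_jP$. Since $B(X^1)U_1=0$, we also have $B_0P\le Q$.

Let $\widetilde W\le K^n\otimes V_1$ be the preimage of $W_1$. We show that
$$Q\otimes V_1\le\widetilde W.\tag{10}$$

Take $e=(j,2,1)$. By the claim, $U_2+\mathcal K_2^j$ has a basis of vectors that are polynomial in $X^2$ over $F$. Every $B_j\otimes y$ sends these vectors into $\widetilde W_e$. This last space is cut out by linear equations over $F(X^1)$. So $B_j\otimes y$ also sends every coefficient of these polynomial vectors into $\widetilde W_e$.

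The supports of those coefficients span a space containing $P$. Since $y$ is arbitrary, $B_jP\otimes V_1\le\widetilde W_e\le\widetilde W$. This proves (10).

Choose bases whose first vectors span $P$ in the source and $Q$ in the target. Since $B_iP\le Q$ for all $i\ge0$,
$$\mathcal A=\begin{pmatrix}\mathcal A_{11}&\mathcal A_{12}\\ \varepsilon\mathcal A_{21}&\mathcal A_{22}\end{pmatrix}$$
with all four blocks $\mathcal A_{pq}$ over $F[[\varepsilon]]$. Multiply the first block row by $\varepsilon$ and divide the first block column by $\varepsilon$. The result is a model in which $\nu$ has increased by $\dim Q-\dim P$. Its constant term is
$$\widehat B=\begin{pmatrix}B_{11}&0\\B'_{21}&B_{22}\end{pmatrix}.$$

We have $B(X^1)U_1=0$. The space $\widetilde W$ contains $\operatorname{im}B(X^1)$, and by (8) it contains $B'(X^1)U_1$. In view of (10), $\widehat B(X^1)$ therefore maps
$$U_1\oplus\big((F^n/P)_K\otimes V_1\big)\quad\text{into}\quad 0\oplus\big(\widetilde W/(Q_K\otimes V_1)\big).$$
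Since $\dim\widetilde W=\dim W_1+an-\dim\ker B(X^1)$, it follows that
$$\dim\ker\widehat B(X^1)\ge\dim\ker B(X^1)+a(\dim Q-\dim P)+(\dim U_1-\dim W_1).$$
By (8), the new model has a strictly larger score. This contradiction proves Proposition 5. ∎

## 7. Arbitrary fields: proof of Theorem 3

Now $F$ has any characteristic and $r<2k$. The notation of Sections 3–6 is no longer in force.

By [Iw, Proposition 2.8], there is a division algebra $D$ of dimension $k^2$ over an infinite centre $K\supseteq F$. It becomes a $k\times k$ matrix algebra after a field extension. Any such $D$ remains a division algebra under purely transcendental extensions of $K$. We also use three facts from [Iw, Lemmas 2.4–2.6].

- **(D1)** The natural map $D\otimes_KD^{\mathrm{op}}\to\operatorname{End}_KD$ is an isomorphism.
- **(D2)** A right $D$-subspace of $E\otimes_KD$ that is closed under left multiplication by $D$ equals $E'\otimes_KD$ for some $E'\le E$.
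- **(D3)** A nonzero map $D\to D$ of the form $p\mapsto\sum_{\alpha=1}^s v_\alpha pu_\alpha$ has $K$-rank at least $k^2/s$.

A *system* consists of a $K$-space $E=\bigoplus_{i=1}^mE_i$ with all $\dim E_i\le r$, a vector $b\in E\otimes D$, and right $D$-linear maps
$$M:E\otimes D\to E\otimes D,\qquad d:E\otimes D\to D.$$
For $y\in D^m$, let $[y]$ act on $E_i\otimes D$ as left multiplication by $y_i$. Define the $K$-multilinear maps
$$\Phi_\ell(y^1,\dots,y^\ell)=d[y^1]M[y^2]\cdots M[y^\ell]b.$$
The *order* of the system is the least $\ell\ge1$ with $\Phi_\ell\ne0$.

**Lemma 12.** *If a system has finite order $\ell$, then the polynomial map $f(y)=\Phi_\ell(y,\dots,y)$ has a nonzero first partial derivative.*

*Proof.* We use induction on $\ell$, for all $D$ and $K$ at once. The case $\ell=1$ is clear. Let $\ell>1$, and suppose all first partial derivatives of $f$ vanish.

**Making the system layered.** Let $R_h\otimes D$ be the span of the vectors $[y^1]M\cdots M[y^g]b$ with $1\le g\le h$. Let $O_h\otimes D$ be the common kernel of the maps $d[y^1]M\cdots M[y^g]$ with $1\le g\le h$.

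Both spaces are stable under every $[y]$. By (D2) they have the stated form, and $R_h$ and $O_h$ are direct sums of their intersections with the $E_i$. Since the order is $\ell$, we have $R_h\le O_{\ell-h}$. Put
$$E^h=R_h/(R_h\cap O_{\ell+1-h}),\qquad1\le h\le\ell.$$
This is a quotient of $R_h/R_{h-1}$, so $\sum_h\dim E_i^h\le r$ for each $i$.

The map $M$ induces maps $E^h\otimes D\to E^{h+1}\otimes D$ for $h<\ell$. Replace $E$ by $\bigoplus_hE^h$. Put $b$ in the first layer, let $d$ be supported on the last layer, and let $M$ vanish on the last layer.

The new system has the same order and the same $\Phi_\ell$. In it, $M$ raises the layer by one, and $E^h\otimes D$ is spanned by the vectors $[y^1]M\cdots M[y^h]b$. Choose a basis of $E$ adapted to the spaces $E_i^h$.

**Two families of ranks.** Let $y$ be generic, let $K'$ be the field generated over $K$ by its coordinates, and put $D'=D\otimes_KK'$. Define
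$$u(y)=(1-M[y])^{-1}b,\qquad v(y)=d(1-[y]M)^{-1},\qquad M'=(1-M[y])^{-1}M.$$
Let $s_i$ and $t_i$ be the dimensions of the $K'$-spans of the $E_i$-coordinates of $u$ and of $v$, respectively.

The derivative of $f$ in direction $z$ is $v[z]u$, and it vanishes by assumption. By (D1), $\sum_\alpha v_\alpha\otimes u_\alpha=0$, where $\alpha$ runs over the coordinates of any one $E_i$. Hence
$$s_i+t_i\le\dim E_i\le r.\tag{11}$$

We claim that
$$s_j<\dim E_j\quad\Longrightarrow\quad s_is_j\ge k^2\ \text{ for some }i.\tag{12}$$

Choose a nontrivial $K'$-linear relation $q(y)u(y)=0$ among the $E_j$-coordinates. Take it to have minimal support, and scale it so that one coefficient is $1$. Then
$$q(y)u(y+z)=\sum_{g\ge1}q(y)(M'[z])^gu(y).\tag{13}$$

The right side comes from the system $(u,M',qM')$ over $D'$. Let $h$ be the highest layer on which $q$ is nonzero, and let $q^h$ be that component. By the spanning property of the layers, $q^hM[z^1]\cdots M[z^{h-1}]b$ is not identically zero.

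Since $qu=0$, this forces $h\ge2$. The displayed expression is then the $(h-1)$-th multilinear map of the new system. So that system has order less than $\ell$. By induction, (13) is nonzero, and its lowest homogeneous part in $z$ has a nonzero partial derivative.

On the other hand, (13) equals $(q(y)-q(y+z))u(y+z)$. Let $q_*(z)$ be the lowest homogeneous part of the power series $q(y)-q(y+z)$. Its support is strictly smaller than that of $q$, so $q_*(z)u(y)\ne0$. Thus $q_*(z)u(y)$ is the lowest part of (13). If all first partial derivatives of $q$ vanished, so would those of $q_*$, which is a contradiction.

So $q$ has a nonzero derivative in some $y_i$. For $p\in D'$, let $\partial_p$ be the derivative of $y_i$ in direction $p$, and consider the map
$$p\longmapsto-(\partial_pq)u=q\,\partial_pu=\sum_{\alpha\text{ in }E_i}(qM')_\alpha\,p\,u_\alpha.$$
It is nonzero by the minimality of the support of $q$. The first expression shows that its rank is at most $s_j$. The last expression can be rewritten with $s_i$ terms. Now (D3) gives (12).

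Transposing the system and passing to $D^{\mathrm{op}}$ gives (12) with $t$ in place of $s$. The spanning property needed for this holds because the maps $d[y^1]M\cdots M[y^{\ell+1-h}]$ have no common kernel on $E^h\otimes D$.

**Conclusion.** Consider only indices $j$ with $E_j\ne0$. By (12) and its transpose, $s_j,t_j>0$. By (11), both are then less than $\dim E_j$, so (12) and its transpose apply to every such $j$.

Let $s=\min_js_j$ and $t=\min_jt_j$. Then (11) and (12) give $k^2\le s(r-t)$ and $k^2\le t(r-s)$. Therefore
$$k^4\le s(r-s)\,t(r-t)\le r^4/16.$$
This contradicts $r<2k$. ∎

*Proof of Theorem 3.* Choose $x\in D^m$ maximizing the $D$-rank of $A(x)=A_0+\sum_{i\ge1}A_ix_i$. If this rank is $n$, then splitting $D$ shows that $k$ is good. Suppose it is less than $n$.

Factor each $A_i$, $i\ge1$, through a space $E_i$ of dimension at most $r$. After row and column operations over $D$,
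$$A(x+y)=\begin{pmatrix}I&0\\0&0\end{pmatrix}+\begin{pmatrix}P_1\\P_2\end{pmatrix}[y]\begin{pmatrix}Q_1&Q_2\end{pmatrix}.$$
Put $M=-Q_1P_1$. The Schur complement of the upper left block is the formal power series
$$\sum_{\ell\ge1}P_2[y](M[y])^{\ell-1}Q_2.\tag{14}$$
It vanishes, because the rank of $A(x)$ is maximal and $K$ is infinite.

Apply Lemma 12 with $d$ any row of $P_2$ and $b$ any column of $Q_2$. None of these systems can have finite order. Hence
$$P_2[y^1]M\cdots M[y^\ell]Q_2=0\qquad\text{for all }\ell\text{ and all }y^1,\dots,y^\ell\in D^m.$$

By multilinearity, (14) also vanishes when $y$ is a generic tuple over $D\otimes_KK^{N\times N}$, for every $N$. After splitting $D$, this says that $A$ is singular on generic tuples of size $kN$. So no multiple of $k$ is good. This is impossible, since some size is good and so are all its multiples. ∎
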